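\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\lct}{lct}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\L}{\mathcal{L}}

\title[Fano complete intersections of codimension two]{Birational geometry of Fano complete intersections:\\ codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E08; Secondary 14J45, 14E07, 14M10}
\keywords{Fano varieties, complete intersections, birational rigidity, maximal singularities}

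\begin{document}

\begin{abstract}
Every smooth Fano complete intersection of index one, codimension two and dimension at least four is birationally superrigid. This settles Pukhlikov's conjecture in codimension two and implies that these varieties are K-stable. The main tool is a set of inequalities, obtained from secant lines, for the self-intersection of a mobile linear system along a subvariety.
\end{abstract}
\maketitle

\section*{Introduction}

A complex Fano manifold of Picard number one is an end product of the Minimal Model Program. Its birational class may contain many other Mori fiber spaces, as it does for projective space. When the index and the degree are small one expects that it contains no other.

\begin{dfn}
A Fano manifold $X$ of Picard number one is \emph{birationally superrigid} if every birational map from $X$ to a Mori fiber space is an isomorphism.
\end{dfn}

Such a variety is not rational, and its birational automorphisms are all biregular. The subject began with the smooth quartic 3-fold of Iskovskikh and Manin, \cite{IM}. Their theorem was extended in several stages to all smooth hypersurfaces of degree $n+1$ in $\P^{n+1}$, $n\geq3$, the last stage being due to de Fernex, \cite{dF}.

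Pukhlikov conjectured that every smooth Fano complete intersection of index one and dimension at least five is birationally superrigid, see \cite{Pu3} and \cite{Su}. I prove the conjecture in codimension two, and I show that there it holds in dimension four as well.

\begin{thm}\label{th:A}
Let $X\subset\P^{n+2}$ be a smooth complete intersection of hypersurfaces of degrees $2\leq d_1\leq d_2$, with $d_1+d_2=n+2$. If $n\geq4$, then $X$ is birationally superrigid.
\end{thm}

The bound on $n$ is sharp, because every line on $X_{2,3}\subset\P^5$ gives a birational involution that is not biregular.

\begin{rem}
For $n\geq5$ the general member was treated by Pukhlikov, \cite{Pu1}. For large $n$, Evans and Pukhlikov bounded the codimension of the locus of possible exceptions, \cite{EP}. Results for all smooth members in large dimension were found by Suzuki, \cite{Su}. The best one I know is due to Zhuang, \cite{Zh}. He proves superrigidity in codimension $r$ for $n\geq10r$, and for $n\geq12$ when $r=2$. This leaves the 28 families with $4\leq n\leq11$. In dimension four, Cheltsov treated the varieties $X_{2,4}\subset\P^6$ that contain no plane, \cite{Ch}, by means of the $8n^2$-inequality; see \cite[\S 0.3]{Pu3} for the history of that inequality. For $X_{3,3}\subset\P^6$ I know of no published proof even for the general member.
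\end{rem}

\begin{cor}\label{co:K}
The varieties of Theorem \ref{th:A} are K-stable.
\end{cor}

This was known for $n\geq12$, \cite{Zh}, and for $d_1=2$, \cite{Hu}.

Part of the argument works in any codimension. It improves Zhuang's bound when there are not too many equations of low degree.

\begin{thm}\label{th:B}
Let $X\subset\P^{n+r}$ be a smooth Fano complete intersection of index one and multidegree $(d_1,\dots,d_r)$, with $r\geq2$ and all $d_i\geq2$. If
\[
n\geq3r\qquad\text{and}\qquad\sum_{i=1}^r\frac1{d_i-1}\leq2,
\]
then $X$ is birationally superrigid.
\end{thm}

Here is the idea. Let $M\sim_\Q-K_X$ be a mobile boundary. Pukhlikov's method of cones, \cite{Pu2}, as extended by Suzuki, \cite[Proposition 2.1]{Su}, bounds the multiplicity of $M^2$ along subvarieties of dimension at least $2r$. I compute instead with Schubert classes on the variety of secant lines through the points of a given subvariety. This gives bounds already along subvarieties of dimension $r+1$ and $r$. The bound in dimension $r+1$, together with a variant of Zhuang's vanishing argument, proves Theorem \ref{th:B}. The bound in dimension $r=2$ is what makes it possible to exclude curves and points on 4-folds and 5-folds.

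\section{Maximal singularities and secant lines}

In this section $X\subset\P^{n+r}$ is a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_r)$, with $d_i\geq2$. It need not be Fano. The hyperplane class is $H$ and the degree is $d=\prod d_i$. Define $e_i$ by
\[
\prod_{i=1}^r\bigl(1+(d_i-1)t\bigr)=\sum_ie_it^i .
\]
Thus $e_i=0$ unless $0\leq i\leq r$, and $\sum e_i=d$. When $X$ is Fano of index one, $e_1=n$.

\begin{dfn}
A \emph{mobile pair} $(X,M)$ consists of $X$ and $M=\frac1N\H$, where $\H\subset|\O_X(N)|$ is a pencil without fixed components. Its \emph{self-intersection} $W=M^2$ is $1/N^2$ times the cycle of the base scheme of $\H$. It is an effective $\Q$-cycle of class $H^2$ and degree $d$. Restrictions to a linear section $Y$ are written $M_Y$ and $W_Y$.

A \emph{maximal singularity} is an exceptional divisor over $X$ with negative discrepancy for $(X,M)$. Its image in $X$ is a \emph{maximal center}.
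\end{dfn}

By the Noether--Fano inequality, \cite{Co}, if $X$ has index one and is not superrigid, then $(X,\frac1N\H)$ is not canonical for some mobile system $\H\subset|\O_X(N)|$. This remains true for a general pencil in $\H$. So Theorems \ref{th:A} and \ref{th:B} reduce to showing that no mobile pair has a maximal center.

I use the following standard facts, see \cite{Ko} and \cite[Chapter 9]{La}.
\begin{itemize}
\item[(a)] The multiplicity of $M$ along a maximal center is greater than $1$. An effective $\Q$-divisor on a smooth variety is klt wherever its multiplicity is less than $1$.
\item[(b)] (Inversion of adjunction.) Let $Y$ be a smooth hyperplane section that meets $W$ properly. If $Y$ contains a maximal center $\Gamma$, then $(Y,M_Y)$ is not log canonical (lc) along $\Gamma$. If $(X,M)$ is not lc at $x\in Y$, then neither is $(Y,M_Y)$.
\item[(c)] (Bertini.) Cutting with a general member of a linear system preserves discrepancies away from the base locus of the system. A general hyperplane section preserves the multiplicity of a cycle at every point, \cite[\S 4]{dFEM1}.
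\end{itemize}
Combining (b) and (c) gives:
\begin{itemize}
\item[(d)] Let $x$ be a general point of a maximal center $\Gamma$. Let $Y$ be a general linear section through $x$, of codimension greater than $\dim\Gamma$ and of dimension at least $2$. Then $(Y,M_Y)$ is not lc at $x$.
\end{itemize}

If a pair on a smooth surface is not lc at a point, then a weighted blow up detects this, \cite[Theorem 1]{Ka}. That is, there are local coordinates $y,z$ and a rational number $b\geq1$ such that the boundary has order greater than $1+b$ for the weights $\operatorname{wt}(y,z)=(1,b)$. The next Lemma collects the consequences I need. They are variants of inequalities of Corti, \cite[Theorem 3.1]{Co}, and of Demailly and Pham, \cite{DP}.

\begin{lem}\label{le:surf}
Let $x\in S$ be a smooth surface germ, and let $M$ be a positive rational multiple of a pencil without fixed components. Put $m=\mult_xM$ and $u=(M^2)_x$. Assume that $(S,M)$ is not lc at $x$. Then $u>4$.

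If $m\leq2$, then $m>1$ and the tangent cone of $M$ has a unique linear factor of multiplicity greater than $m/2$. Let $m'$ and $u'$ be the multiplicity and the local self-intersection of the strict transform of $M$ at the corresponding infinitely near point. Then
\[
u>\frac{m^2}{m-1},\qquad u'>\frac{(2-m)m^2}{m-1}\geq4(2-m).
\]
If $m\leq3/2$, then also $m+m'>2+2/(u-2)$.
\end{lem}

\begin{proof}
Let $f>1+b$ be the order of $M$ for weights $(1,b)$ as above. Then
\[
u\geq f^2/b>b+2+1/b\geq4.
\]
From $f\leq bm$ we get $m>1$ and $b>1/(m-1)$.

Let $m\leq2$. Then $1/(m-1)\geq1$, and $b+2+1/b$ is increasing for $b\geq1$. This gives the bound on $u$. A monomial $y^{m-k}z^k$ in the tangent cone satisfies $m+k(b-1)>1+b$. Hence $k>1\geq m/2$, and $z$ is the required factor.

The strict transform has order $f-m$ for the weights $(1,b-1)$ on $(y,z/y)$. Therefore
\[
u'>\frac{(s+2-m)^2}{s},\qquad\text{where } s=b-1>\frac{2-m}{m-1}\geq2-m.
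\]
The function $(s+2-m)^2/s$ is increasing for $s\geq2-m$, and the bound on $u'$ follows.

If $m\leq3/2$, then $2<b<u-2$. The number $m+m'$ is the order of $M$ for the weights $(1,2)$. So it is at least $2f/b>2+2/b$.
\end{proof}

The next Lemma is the projection method of \cite{Pu2} and \cite{dFEM1}.

\begin{lem}\label{le:proj}
\begin{itemize}
\item[i)] Let $(Y,M)$ be a mobile pair of dimension $k+1$ that is not lc at $x$. Let $\pi\colon Y\dashrightarrow\P^k$ be a general linear projection. Then $(\P^k,\frac14\pi_*W)$ is not lc at $\pi(x)$.
\item[ii)] Let $B$ be an effective $\Q$-divisor on $\P^k$ that is klt outside a finite set. If $\deg B<k$, then $B$ is klt. If $\deg B<k+1$, then the multiplier ideal $\J(B)$ has colength at most one.
\end{itemize}
\end{lem}

\begin{proof}
Let $f$ be a smooth proper morphism of relative dimension one between smooth varieties. Let $V$ be a local complete intersection of codimension two on which $f$ is finite. Then \cite[Theorem 1.1]{dFEM1} says that $f$ maps non-klt centers of $cV$ to non-klt centers of $\frac{c^2}4f_*[V]$.

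Blow up the base points of $\pi$. The fiber through $x$ is a smooth curve, so $\pi$ becomes smooth and proper over a neighborhood of $\pi(x)$. The base scheme $V$ of the pencil misses the center of projection, so $\pi$ is finite on it. Taking $c$ slightly smaller than $1/N$ proves i).

For ii), Nadel vanishing gives $H^1(\J(B)(-1))=0$ in the first case and $H^1(\J(B))=0$ in the second. The colength is thus at most $h^0(\O(-1))=0$, respectively $h^0(\O)=1$.
\end{proof}

The idea of studying $M$ through the multiplier ideal of $(2-\varepsilon)M$ is Zhuang's, \cite{Zh}. In the following version a B\'ezout estimate replaces his count of lattice points.

\begin{lem}\label{le:nadel}
Let $(Y,M)$ be a mobile pair of dimension $k\geq3$ and degree $d$, with $K_Y=qH$ and $q\geq0$. Assume that $(Y,2M)$ is lc outside a finite set and that
\[
d(q+3)^{k-2}\leq k^k.
\]
Then $(Y,M)$ is lc.
\end{lem}

\begin{proof}
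Suppose that a divisorial valuation $v$, with log discrepancy $A$ over $Y$, has $v(M)>A$. Choose $c<2$ with $c\,v(M)>2A$. The ideal $\J=\J(cM)$ defines a finite scheme $\Sigma$, and $v(\J)>c\,v(M)-A>A$. In particular the center of $v$ is a point $x$.

By Nadel vanishing and projective normality, the forms of degree $q+2$ surject onto $H^0(\O_\Sigma)$. So the ideal of $\Sigma$ in projective space is $(q+3)$-regular, and $\J(q+3)$ is globally generated.

Let $f_1,f_2$ span the pencil, and let $g_1,\dots,g_{k-2}$ be general sections of $\J(q+3)$. These $k$ forms have finitely many common zeros on $Y$. By B\'ezout, the ideal
\[
\mathfrak a=(f_1,f_2,g_1^N,\dots,g_{k-2}^N)\subset\O_{Y,x}
\]
has multiplicity $e(\mathfrak a)\leq N^kd(q+3)^{k-2}\leq(kN)^k$. On the other hand $v(\mathfrak a)>NA$, so $\lct(\mathfrak a)<1/N$. This contradicts the inequality $e(\mathfrak a)\geq(k/\lct(\mathfrak a))^k$ of \cite{dFEM2}.
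\end{proof}

I now come to the secant lines. Let $Z\subset X$ be an irreducible subvariety of degree $\delta$ and dimension $j$, with $1\leq j\leq n-2$. Let $\nu\colon Z'\to Z$ be a resolution. Let $U$ be the blow up of $Z'\times X$ along the graph of $\nu$, with exceptional divisor $p\colon E\to Z'$. The two factors give hyperplane classes $H_1$ and $H_2$ on $U$. They have the same restriction $H$ to $E$.

The divisor $E$ is the bundle of lines in $T=\nu^*T_X(-1)$, and its class $\O(1)$ is $\zeta=H-E_{|E}$. A cycle class of codimension $c$ on $E$ can be written $K=\sum_i\zeta^{c-i}p^*\alpha_i$, with $\alpha_i$ of codimension $i$ in $Z'$. Put
\[
K_i=\frac1\delta\,\alpha_i\cdot H^{j-i}\quad\text{for } i\leq j,\qquad K_i=0\quad\text{for }i>j.
\]
For a cycle $K$ of dimension $l$ on $U$ put
\[
\sigma(K)=\frac1\delta\,K\cdot\sigma_l,\qquad\text{where }\ \sigma_l=\sum_{i=0}^lH_1^i(H_2-E)^{l-i}.
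\]

\begin{lem}\label{le:sigma}
\begin{itemize}
\item[i)] If $K$ is effective, then $\sigma(K)\geq0$.
\item[ii)] If $K$ is a cycle on $E$, then $\sigma(K)=\sum_iK_ie_{j-i}$.
\item[iii)] For $1\leq c\leq n$ one has $\sigma(H_2^c)=\sum_{i>j-c}e_i$.
\end{itemize}
\end{lem}

\begin{proof}
Joining the two points defines a morphism from $U$ to the Grassmannian of lines in $\P^{n+r}$. The pull back of the tautological subbundle is an extension of $\O(E-H_2)$ by $\O(-H_1)$. Its Segre classes are the $\sigma_l$. They are pull backs of special Schubert classes, so i) follows from Kleiman transversality.

The Euler and normal sequences give $c(T)^{-1}=(1-H)\sum_ie_iH^i$. Hence $p_*\zeta^{n-1+l}=(e_l-e_{l-1})H^l$. The contribution of $\zeta^{c-i}p^*\alpha_i$ to $\sigma(K)$ is therefore
\[
K_i\sum_{l\geq0}(e_{j-i-l}-e_{j-i-l-1})=K_ie_{j-i}.
\]
This is ii).

The class $H_2^n$ is represented by $d$ copies of $Z'$ disjoint from $E$, so $\sigma(H_2^n)=d$. For $l\geq j$ we have $\sigma_{l+1}=(H_2-E)\sigma_l$. Thus for $c<n$, using ii),
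\[
\sigma(H_2^c)=\sigma(H_2^{c+1})-\sigma(H_2^c\cdot E)=\sigma(H_2^{c+1})-e_{j-c}.
\]
Descending induction on $c$ gives iii).
\end{proof}

Let $(X,M)$ be a mobile pair, and put $m=\mult_ZM$ and $u=\mult_ZW$. Let $\widetilde M\equiv H_2-mE$ and $\widetilde W$ be the strict transforms on $U$ of $Z'\times M$ and $Z'\times W$. Then
\[
\widetilde M^2=\widetilde W+D,
\]
where $D$ is an effective $\Q$-divisor on $E$. The fiber of $U$ over a general point $z\in Z$ is the blow up of $X$ at $z$. Restricting to it shows that $u=m^2+D_0$. Put $w=(1-m)^2-D_1$.

\begin{lem}\label{le:sec}
With this notation
\begin{gather}
me_j\leq\sum_{i\geq j}e_i,\label{eq:1}\\
0\leq\sigma(D)=D_0e_j+D_1e_{j-1}\leq(1-m)^2e_{j-1}+(1-m^2)e_j+\sum_{i>j}e_i.\label{eq:2}
\end{gather}
If $j\geq2$, then also
\begin{equation}\label{eq:3}
ue_j+(1-u-w)e_{j-1}+we_{j-2}\geq0.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{le:sigma} we have $\sigma(E)=e_j$, $\sigma(H_2\cdot E)=e_{j-1}$ and $\sigma(E^2)=e_{j-1}-e_j$. So \eqref{eq:1} says that $\sigma(\widetilde M)\geq0$. The right hand side of \eqref{eq:2} is $\sigma(\widetilde M^2)$, and $D$ and $\widetilde W$ are effective.

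For \eqref{eq:3}, consider the effective cycle $K=\widetilde W\cdot E$. Its class on $E$ is
\[
\bigl(m\zeta+(1-m)H\bigr)^2+D\cdot(\zeta-H).
\]
Hence $(K_0,K_1,K_2)=(u,1-u-w,w)$, and \eqref{eq:3} says that $\sigma(K)\geq0$.
\end{proof}

Part i) of the next Lemma is known, see \cite{Pu2} and \cite{Su}.

\begin{lem}\label{le:bounds}
\begin{itemize}
\item[i)] If $j\geq r$, then $m\leq1$.
\item[ii)] If $r=2$ and $j=1$, then $2m+(e_1-1)m^2\leq d$.
\item[iii)] If $r=2$ and $j\geq2$, then $u\leq1+e_1/3$.
\item[iv)] If $\sum1/(d_i-1)\leq2$, then $(X,2M)$ is lc outside a closed set of dimension at most $r$.
\end{itemize}
\end{lem}

\begin{proof}
Passing to a subvariety of $Z$, we may assume $j=r$ in i) and iii). Then i) is \eqref{eq:1}. Part ii) says that the right hand side of \eqref{eq:2} is not negative.

For $j=r=2$, the inequalities \eqref{eq:2} and \eqref{eq:3} read
\[
(u-1)e_2\leq we_1,\qquad(e_1-1)w\leq e_2+(u-1)(e_2-e_1).
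\]
Eliminating $w$ gives $u-1\leq e_1e_2/(e_1^2-e_2)$. Since $e_2\leq e_1^2/4$, this proves iii).

For iv), suppose that $(X,2M)$ is not lc along a subvariety $Z$ of dimension $j=r+1$. It lies in the base locus, so $j\leq n-2$. By \eqref{eq:2} we have $0\leq w\leq(1-m)^2$. Since $e_{r-1}/e_r=\sum1/(d_i-1)\leq2$, inequality \eqref{eq:3} gives
\[
u-1\leq(e_{r-1}/e_r-1)w\leq(1-m)^2.
\]
That is, $u-m^2\leq2(1-m)$. By i) we have $2m\leq2$. Apply Lemma \ref{le:surf} to $2M$ on a general surface through a general point of $Z$. It shows that the strict transform of $M$ has local self-intersection greater than $2(1-m)$ at an infinitely near point. Hence $u-m^2>2(1-m)$, a contradiction.
\end{proof}

On 4-folds I need more precise information about planes and cones.

\begin{lem}\label{le:cone}
Let $(X,M)$ be a mobile pair with $X=X_{2,4}$ or $X=X_{3,3}$ in $\P^6$.
\begin{itemize}
\item[i)] Let $C$ be an irreducible curve of degree at least $2$ in a plane $\Pi\subset X$. Then $\mult_CM\leq5/4$.
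\item[ii)] Let $X=X_{3,3}$, and let $Z\subset X$ be an irreducible surface that is a cone. Then $(X,2M)$ is lc at the general point of $Z$.
\end{itemize}
\end{lem}

\begin{proof}
Here $e_1=4$ and $e_2\leq4$. For any surface $Z$ we have $m\leq1$, so \eqref{eq:2} gives
\begin{equation}\label{eq:8}
\sigma(D)\leq8(1-m).
\end{equation}

For i) take $Z=Z'=\Pi$ and put $\gamma=\mult_CM$. The multiplicity of $\widetilde M$ along $p^*C$ is at least $\gamma-m$. Thus $D\geq(\gamma-m)^2p^*C$, while $\sigma(p^*C)=4\deg C\geq8$. By \eqref{eq:8} we get $\gamma\leq m+\sqrt{1-m}\leq5/4$.

For ii) let $Z'$ be the ruled surface over the normalization of the base curve of the cone. Let $f$ be a fiber, and let $g$ be the section contracted to the vertex. Then $H\cdot g=0$, $g^2=-\delta$ and $H\equiv g+\delta f$.

Suppose that $(X,2M)$ is not lc along $Z$. Apply Lemma \ref{le:surf} to $2M$ on a general surface through a general point $z\in Z$. It follows that the tangent cone of $M$ at $z$ has a component of multiplicity greater than $m/2$. This component is unique and is a hyperplane. These hyperplanes sweep out a prime divisor $G\subset E$ of degree one on the fibers of $p$. The coefficient of $G$ in $D$ is the local self-intersection of $M$ at the infinitely near point, so it is greater than $2(1-m)$.

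Write $G\sim\zeta-p^*\L$, with $\L$ a line bundle on $Z'$, and $\L\equiv\alpha H+\beta g$. Then $\sigma(G)=4-4\alpha$. To contradict \eqref{eq:8} it is enough to prove that $\alpha\leq0$.

The equation of $G$ is a map $\L\to\nu^*\Omega_X(1)$. It has finitely many zeros, since $G$ is prime. The target is trivial on $g$, so $\L\cdot g\leq0$, that is, $\beta\geq0$. Consider the subsheaf $\L'=\L(-\lceil\beta\rceil g)$ of $\L$. Its class is $\alpha H-\varepsilon g$ with $0\leq\varepsilon<1$. If $\alpha>0$, then
\[
\L'+2H\equiv(\alpha+2-\varepsilon)H+\varepsilon\delta f
\]
is nef and big. So $H^1(Z',-\L'-2H)=0$ by Kawamata--Viehweg vanishing. The conormal sequence
\[
0\to\O_{Z'}(-2H)^{\oplus2}\to\nu^*\Omega_{\P^6}(1)\to\nu^*\Omega_X(1)\to0
\]
now shows that $\L'$ lifts to $\nu^*\Omega_{\P^6}(1)\subset\O_{Z'}^{\oplus7}$. This is impossible, because $\L'\cdot H=\alpha\delta>0$.
\end{proof}

When $r=2$ the condition on the degrees in Theorem \ref{th:B} is automatic. So that Theorem contains the case $n\geq6$ of Theorem \ref{th:A}. The remaining cases are the following.

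\begin{thm}\label{th:low}
Let $X$ be a smooth complete intersection $X_{2,4}$ or $X_{3,3}$ in $\P^6$, or $X_{2,5}$ or $X_{3,4}$ in $\P^7$. Then no mobile pair $(X,M)$ has a maximal center.
\end{thm}

Theorems \ref{th:low} and \ref{th:B} are proved, independently of each other, in the next section.

\section{Exclusion}

\begin{proof}[Proof of Theorem \ref{th:low}]
We have $d\leq9$ for $n=4$, and $d\leq12$ for $n=5$. Lemma \ref{le:bounds} gives three facts.
\begin{itemize}
\item A maximal center is a curve or a point.
\item The multiplicity of $M$ along any curve is at most $3/2$.
\item Outside a set of dimension at most one, the multiplicity of $W$ is at most $7/3$ for $n=4$, and at most $8/3$ for $n=5$.
\end{itemize}
For $n=5$, the Lefschetz theorem shows that every 3-fold in $X$ has degree divisible by $d$. In particular the coefficients of $W$ are then at most $1$.

The centers are excluded in the following order.
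\begin{description}
\item[Step 1] Lines.
\item[Step 2] Curves of degree at least $2$.
\item[Step 3] Points, when $X\neq X_{3,3}$.
\item[Step 4] Points on $X_{3,3}$.
\end{description}

\medskip\noindent\textsc{Step 1: lines.}
Suppose that a line $L$ is a maximal center. Put $m=\mult_LM$ and $u=\mult_LW$. I first show that
\begin{equation}\label{eq:u}
u\leq9\ \text{ for }n=4,\qquad u\leq6\ \text{ for }n=5.
\end{equation}
The first bound is just $u\leq d$. Let $n=5$. The Gauss map of $X$ is finite, so the embedded tangent spaces $T_zX$, for $z\in L$, meet in a linear space of dimension at most $4$. A 3-fold in $X\cap\P^4$ would have degree at most $d_2<d$, which is impossible. So for general $z\in L$ no component of $W$ lies in $T_zX$. A general tangent hyperplane section at $z$ is singular at $z$ and meets $W$ properly. This gives $2u\leq d$.

Let $V\subset\P^5$ be a general 3-dimensional linear section of $X$ containing $L$. It is smooth, $K_V=(n-4)H$, and $\deg N_{L/V}=2-n$. By (b), the pair $(V,M_V)$ is not lc along $L$. Let $V_1$ be the blow up of $V$ along $L$, with exceptional divisor $E_0$, and let $M_1$ be the strict transform of $M_V$.

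Apply Lemma \ref{le:surf} to a general hyperplane section of $V$, at its point on $L$. The infinitely near points so obtained form a section $G$ of $E_0\to L$. In the notation of that Lemma, $m'=\mult_GM_1$, and $u'$ is the coefficient of $G$ in $M_1^2$. The system $|H-E_0|$ is free, so there are two cases.

\smallskip\noindent\textsc{Case 1.1: $(H-E_0)\cdot G\geq1$.}
Then
\[
d-2m-(n-1)m^2=M_1^2\cdot(H-E_0)\geq u'>\frac{(2-m)m^2}{m-1}.
\]
With $t=m-1>0$ this gives
\[
d>2m+(n-2)m^2+\frac{m^2}{m-1}\geq n+2+(2n-1)t+\frac1t\geq n+2+2\sqrt{2n-1}.
\]
So $d>11$ for $n=4$ and $d>13$ for $n=5$, a contradiction.

\smallskip\noindent\textsc{Case 1.2: $(H-E_0)\cdot G=0$.}
Now the projection from $L$ contracts $G$. Hence $G$ is the normal direction of $L$ in a plane $\Pi$ tangent to $V$ along $L$. I restrict to a hyperplane section through $\Pi$ and correct by the residual plane curve. This device is borrowed from the exclusion of plane curves on quartic 3-folds, \cite{CM}, \cite{Me}.

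The equations of $V$ restrict on $\Pi$ to $\ell^2F_1$ and $\ell^2F_2$, where $\ell$ defines $L$ and $\deg F_i=d_i-2$. They are not both zero, since $\Pic V=\Z H$. Let
\[
\Delta=(F_1=F_2=0)\subset\Pi.
\]
As $d_1\leq3$, the scheme $\Delta$ is either finite, possibly empty, or a plane curve of degree $\gamma\leq d_2-2$. In the finite case put $\gamma=0$. In both cases $n-\gamma\geq d_1$.

Let $V_2$ be the blow up of $V_1$ along $G$, with exceptional divisor $E_1$. I keep the name $E_0$ for the total transform of $E_0$. Since $E_0\cdot G=1$, adjunction gives $\deg N_{G/V_1}=1-n$. The nonzero intersection numbers on $V_2$ are
\[
H^3=d,\quad HE_0^2=HE_1^2=E_0E_1^2=-1,\quad E_0^3=n-2,\quad E_1^3=n-1.
\]

Perform the same two blow ups on $\P^5$. The strict transform of $\Pi$ is isomorphic to $\Pi$. On it $E_0$ and $E_1$ both restrict to $L$, and it meets $V_2$ in the scheme $\Delta$. So the hyperplanes through $\Pi$ give a net in $|H-E_0-E_1|$ on $V_2$ with base scheme $\Delta$, and $E_0\equiv E_1\equiv H$ on $\Delta$.

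Let $S$ be a general member of this net. It is smooth outside $\Delta$. When $\Delta$ is a curve, $S$ is also smooth at its generic points, because $\Delta$ has embedding dimension at most two. Thus $S$ is normal, and $K_S=(n-3)H$. Let $M_2\equiv H-mE_0-m'E_1$ be the strict transform of $M_V$, and put $\beta=m+m'$. Then
\[
M_2^2\cdot S=d-2\beta+\beta^2-n(m^2+m'^2).
\]
Every fixed curve of $M_{2|S}$ is a component of $\Delta$. I claim that
\begin{equation}\label{eq:theta}
M_2^2\cdot S+\frac{\gamma(\beta-1)^2}{n-\gamma}\geq0.
\end{equation}

This is clear if $\Delta$ is finite. Let $\Delta$ be a curve. It is a local complete intersection in $V_2$, and the net generates its twisted conormal bundle, which has rank two. A general section of this bundle has no zeros. So $\Delta$ is a Cartier divisor on $S$. For each component $\Delta_i$, adjunction gives
\[
\Delta\cdot\Delta_i=(\gamma-n)\deg\Delta_i<0.
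\]
Hence the intersection form on the $\Delta_i$ is negative definite.

We also have $M_2\cdot\Delta_i=(1-\beta)\deg\Delta_i$. So the class
\[
\Theta=M_{2|S}-\frac{\beta-1}{n-\gamma}\Delta
\]
is orthogonal to every $\Delta_i$. The mobile part of $M_{2|S}$ has nonnegative square, and it differs from $\Theta$ by a combination of the $\Delta_i$. Therefore $\Theta^2\geq0$, which is \eqref{eq:theta}.

Using $m^2+m'^2\geq\beta^2/2$ and $n-\gamma\geq d_1$, we obtain
\[
\psi(\beta):=d-1+\frac n{d_1}(\beta-1)^2-\frac n2\beta^2\geq0.
\]
The function $\psi$ is strictly decreasing for $\beta\geq1$. For $X_{2,4}$ and $X_{3,3}$ the value $\psi(9/4)$ is $0$ and $-1/24$ respectively. For $X_{2,5}$ and $X_{3,4}$ the value $\psi(5/2)$ is $-1$ and $-7/8$. Thus $\beta\leq9/4$ for $n=4$, and $\beta<5/2$ for $n=5$. But Lemma \ref{le:surf} and \eqref{eq:u} give $\beta>2+2/7$ for $n=4$, and $\beta>5/2$ for $n=5$. This contradiction ends Step 1.

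\medskip\noindent\textsc{Step 2: other curves.}
Suppose that a curve $C$ of degree at least $2$ is a maximal center. Let $F$ be a general hyperplane section of $X$. Choose distinct points $x,x'\in C\cap F$, and let $L$ be the line joining them. Both points are maximal centers of $(F,M_F)$.

\smallskip\noindent\textsc{Case 2.1: $n=5$.}
Let $V$ be the section of $F$ by a general hyperplane through $L$. It is a smooth 3-fold, whether or not $L\subset F$. By (b), the pair $(V,M_V)$ is not lc at $x$ and at $x'$. By (c), the multiplicity of $W_F$ is at most $8/3$ outside a finite set. So every coefficient of $W_V$, including that of $L$, is at most $8/3$.

Let $\pi\colon V\dashrightarrow\P^2$ be a general projection, and put $B=\frac14\pi_*W_V$. Then $\deg B\leq3$, and the coefficients of $B$ are at most $2/3$. By Lemma \ref{le:proj} i), $B$ is not lc at two distinct points. This contradicts Lemma \ref{le:proj} ii) for $(1-\varepsilon)B$.

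\smallskip\noindent\textsc{Case 2.2: $n=4$.}
Put $m=\mult_CM\leq3/2$ and $u=\mult_CW$. By (d) and Lemma \ref{le:surf},
\[
u>\frac{m^2}{m-1}\geq\frac92.
\]
Let $a$ be the coefficient of $L$ in the 1-cycle $W_F$. Intersecting $W_F-aL$ with a general hyperplane through $L$ gives $d-a\geq2(u-a)$. Hence $a\geq2u-d>0$.

A general hyperplane section of an irreducible surface is irreducible and reduced. So $L=\Pi\cap F$ for a plane $\Pi$ that has coefficient $a$ in $W$. Since $F$ is general and $x\in\Pi$, the plane contains $C$. From $a\leq7/3$ we get $u\leq17/3$. But Lemma \ref{le:cone} i) gives $m\leq5/4$, and so $u>25/4$. This is a contradiction.

\medskip\noindent\textsc{Step 3: points.}
Suppose that a point $x$ is a maximal center. Let $F$ be a general hyperplane section through $x$, so that $(F,M_F)$ is not lc at $x$. Let $\pi\colon F\dashrightarrow\P^{n-2}$ be a general projection. Put
\[
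B=\tfrac14\pi_*W_F,\qquad o=\pi(x).
\]
By Lemma \ref{le:proj} i), $B$ is not lc at $o$.

The divisor $B$ is klt outside a finite set. For $n=4$ this holds because its coefficients are at most $7/12$.

For $n=5$, a general plane section of $4B$ is a general projection of the 1-cycle $W_V$, where $V$ is a general linear section of $X$ of codimension two. This cycle has coefficients at most $1$, and multiplicity at most $8/3$ at every point. A general projection of a reduced curve to the plane is birational, preserves the multiplicities at the singular points, and creates only double points. So $B$ has multiplicity at most $2/3$ outside a finite set.

If $X\neq X_{3,3}$, then $\deg B=d/4\leq n-2$. This contradicts Lemma \ref{le:proj} ii) for $(1-\varepsilon)B$.

\medskip\noindent\textsc{Step 4: points on $X_{3,3}$.}
Keep the notation of Step 3. Now $B\subset\P^2$ has degree $9/4$. The goal is the following.

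\smallskip\noindent\emph{Claim. Every component of $W$ with coefficient greater than $1$ is a cone with vertex $x$.}

\smallskip
Grant the Claim for a moment. The pair $(X,2M)$ is generically lc along the components of $W$ with coefficient at most $1$, by Lemma \ref{le:surf}. It is generically lc along the other components by Lemma \ref{le:cone} ii). So $(X,2M)$ is lc outside a set of dimension at most one, and $(F,2M_F)$ is lc outside a finite set. Lemma \ref{le:nadel} applies with $k=3$, $q=0$ and $d=9$, since $9\cdot3=3^3$. It shows that $(F,M_F)$ is lc, a contradiction.

To prove the Claim, suppose that a component $Z$ of $W$ has coefficient $a>1$ and is not a cone with vertex $x$. Put
\[
\delta=\deg Z\leq8,\qquad\mu=\mult_xZ,\qquad k=\delta-\mu\geq1.
\]

\smallskip\noindent\emph{A lower bound for $\mu$.}
Choose coordinates $y,z$ at $o$ and weights $(1,b)$ with $\ord B>1+b$. For $c<4/3$, the divisor $cB$ has coefficients less than $1$ and degree less than $3$. By Lemma \ref{le:proj} ii) we have $y\in\J(cB)$, so $2+b>c\ord B$. Letting $c$ tend to $4/3$ gives $b<2$. We may therefore replace $z$ by its linear part, and assume that $z=0$ is a line $\lambda$. Put $s=b-1$.

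We have $\ord\lambda=1+s$. A plane curve $R$ that does not contain $\lambda$ satisfies
\[
\ord R\leq\min\{\deg R,\ (1+s)\mult_oR\}.
\]
The coefficient of $\lambda$ in $4B$ is at most $7/3$. The surface $Z$ contains only finitely many lines through $x$, and $F$ contains none of them. So the curve $R=\pi_*(Z\cdot F)$ does not contain $\lambda$. It has degree $\delta$, and multiplicity $\mu$ at $o$. Summing over the components of $4B$ we get
\[
4(2+s)<4\ord B\leq9+\tfrac73s-a(\delta-\ord R).
\]
Since $a>1$, it follows that
\[
\max\{0,\ k-s\mu\}\leq\delta-\ord R<1-\tfrac53s.
\]
Thus $s<3/5$ and $0\leq k-1<s(\mu-5/3)$. Hence $3\mu>5k$. Together with $k+\mu\leq8$ this leaves two possibilities:
\begin{equation}\label{eq:kmu}
k=1,\ \mu\geq2,\qquad\text{or}\qquad k=2,\ \mu\geq4.
\end{equation}

\smallskip\noindent\emph{The shape of $Z$.}
Since $2\mu>\delta$, the surface $Z$ lies in every hyperplane tangent to $X$ at $x$. So $Z\subset T_xX=\P^4$. The scheme $X\cap T_xX$ is a surface, because $\Pic X=\Z H$. In coordinates with $x=(1:0:0:0:0)$, its equations are
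\[
F_i=x_0q_i+c_i,\qquad i=1,2,
\]
where $q_i$ and $c_i$ are forms of degrees $2$ and $3$ in $x_1,\dots,x_4$.

If both $q_i$ vanished on $Z$, then the 3-dimensional cone over $Z$ with vertex $x$ would lie in $X\cap T_xX$. So we may assume that $q_1$ does not vanish on $Z$. Then the projection from $x$ maps $Z$ birationally onto a surface $(Q=0)\subset\P^3$ of degree $k$. The complete intersection $(Q=F_1=0)$ contains $Z$ and has degree $3k$. By \eqref{eq:kmu} we have $\delta\geq3k$, so $Z$ equals this complete intersection as a scheme.

Therefore $F_2\equiv QQ'$ modulo $F_1$, for some nonzero form $Q'$ of degree $3-k$. One of $Q$ and $Q'$ is linear. It defines a $\P^3$ that meets $X$, as a scheme, in a cubic surface $\Phi$. Either $Z=\Phi$, or $Z$ is a sextic with $Z\equiv H^2-\Phi$.

\smallskip\noindent\emph{The coefficient of $Z$.}
The surface $\Phi$ is a local complete intersection in $X$, and
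\[
c(N_{\Phi/X})=\frac{(1+H)^3}{1+3H}=1+3H^2.
\]
Let $S\subset X$ be an irreducible surface. I compute $\Phi\cdot S$ with \cite[Proposition 6.1]{Fu}. If $S\subset\Phi$, then $\Phi\cdot S=3\deg S$. In particular $\Phi^2=9$.

If $S\not\subset\Phi$, then $\Phi\cdot S=-E^2$, where $E$ is the exceptional divisor of the blow up of $S$ along $\Phi\cap S$. The class $h=H-E$ is free, because $\Phi$ is cut out in $X$ by linear forms. So $0\leq h^2\leq h\cdot H\leq H^2$, and hence $|E^2|\leq\deg S$. In every case
\[
-\deg S\leq\Phi\cdot S\leq3\deg S.
\]

Now use $\Phi\cdot W=3$. If $Z=\Phi$, then $3\geq9a-(9-3a)$. If $Z\equiv H^2-\Phi$, then $\Phi\cdot Z=-6$ and $3\leq-6a+3(9-6a)$. Both inequalities say that $a\leq1$. This proves the Claim and the Theorem.
\end{proof}

The higher dimensional cases need only Lemmas \ref{le:nadel} and \ref{le:bounds}.

\begin{proof}[Proof of Theorem \ref{th:B}]
Suppose that a mobile pair $(X,M)$ has a maximal center $\Gamma$. By Lemma \ref{le:bounds} i) we have $\dim\Gamma<r$. Let $Y$ be a general linear section of codimension $r$ through a general point of $\Gamma$. By (d), the pair $(Y,M_Y)$ is not lc. By Lemma \ref{le:bounds} iv) and (c), the pair $(Y,2M_Y)$ is lc outside a finite set.

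We have $K_Y=(r-1)H$ and $k=\dim Y=n-r\geq2r\geq r+2$. Since $\sum d_i=k+2r$, the inequality of arithmetic and geometric means gives
\[
d\leq(2+k/r)^r\leq(2k/r)^r.
\]
Moreover $(r+2)^{r-1}\leq r^r$. This is checked directly for $2\leq r\leq7$, and for $r\geq8$ it follows from $(1+2/r)^r<8$. Therefore
\[
d(r+2)^{k-2}\leq(2k/r)^r\,r^{2r}\,k^{k-2r}=(2r)^rk^{k-r}\leq k^k.
\]
Lemma \ref{le:nadel} now shows that $(Y,M_Y)$ is lc, a contradiction.
\end{proof}

Theorems \ref{th:B} and \ref{th:low} together prove Theorem \ref{th:A}.

\begin{proof}[Proof of Corollary \ref{co:K}]
By \cite{SZ}, a birationally superrigid Fano manifold $X$ is K-stable if $\lct(X;D)>1/2$ for every effective $D\sim_\Q-K_X$. For the complete intersections of Theorem \ref{th:A} this inequality is proved in \cite[\S 3]{Zh}.
\end{proof}

\end{document}
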